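\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\BB}{\mathbb B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cI}{\mathcal I}
\newcommand{\sF}{\mathsf F}
\newcommand{\bn}{\mathbf n}
\newcommand{\bmm}{\mathbf m}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ot}{\otimes}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newenvironment{pf}[1][Proof]{\par\noindent{\it #1.}\enspace}
{\hfill$\square$\par\medskip}

\begin{document}

\begin{center}
{\Large\bf Bethe ansatz for quantum loop algebras\\[3pt] of arbitrary type}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
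\end{center}

\begin{abstract}
We describe the spectrum of twisted transfer matrices for quantum loop algebras
defined by arbitrary non-chiral rational exchange functions. These include the
quantum affinizations of all symmetrizable Kac--Moody algebras and the algebras
of symmetric quivers. For any two irreducible modules with rational highest
weights we prove the Frenkel--Reshetikhin formula, with Baxter operators that
are polynomial in the spectral parameter and rational in the twist. For twists
outside explicit hypersurfaces, all their eigenvalues satisfy the Bethe
equations, and all eigenvectors come from projections of Drinfeld currents.
\end{abstract}

\section{Introduction}

A general formula for the eigenvalues of transfer matrices of a quantum affine
algebra was conjectured in \cite{FR}. One takes the $q$-character of the
auxiliary module $V$ and replaces its variables by ratios of polynomials $Q_i$,
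which depend on the eigenvector but not on $V$. The formula was proved in
\cite{FH}, and the Bethe equations for the roots $t_a$ of the $Q_i$ were proved
in \cite{FJMM3}. They have the form
\begin{equation}\label{BE}
\psi_{i_a}(t_a)\prod_{b\ne a}g_{i_ai_b}(t_a/t_b)=p_{i_a},\qquad a=1,\dots,n .
\end{equation}
Here $\psi$ is the highest weight of the module on which the transfer matrices
act, $p$ is the twist, and the $g_{ij}$ are the exchange functions of the
Drinfeld currents \cite{D}.

Currents, $q$-characters and equations \eqref{BE} make sense for much more
general $g_{ij}$. One obtains quantum toroidal algebras, affinizations of
Kac--Moody algebras \cite{H}, and algebras attached to quivers. The gauge/Bethe
correspondence \cite{NS} predicts that \eqref{BE} still governs the spectrum;
see \cite{FJM} for toroidal $\mathfrak{gl}_N$ and \cite{GLY} for quiver
algebras. This was established for toroidal $\mathfrak{gl}_1$ in
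\cite{FJMM1,FJMM2}, and for the modules given by the $K$-theory of Nakajima
varieties in \cite{PSZ,AO}. Borel subalgebras, coproducts and $R$-matrices are
now available far beyond these cases \cite{N1,N2,COZZ}, as are dynamical Weyl
groups \cite{Z}. To our knowledge the spectrum has remained open, already for
toroidal algebras of non-simply-laced type.

For $\mathfrak{gl}_N$ the eigenvectors are given by the nested Bethe ansatz
\cite{KR}. Off-shell Bethe vectors for any quantum affine algebra were defined
in \cite{EKP} by applying the projections of \cite{ER} to products of currents.
We use this definition. We also use the description of a triangular factor of
the $L$-operator by the same projections, given for $\mathfrak{gl}_N$ in
\cite{KPT}. The eigenvector property of the projections was proved for
$\mathfrak{gl}_N$ in \cite{FKPR}.

Here we solve the spectral problem for all exchange functions that are finite
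and nonzero at $0$ and $\infty$. This is the non-chiral case; for obstructions
in the chiral case see \cite{GLY}. Both modules are arbitrary irreducible
modules with rational highest weights, and the parameters of the algebra need
not be generic. We construct commuting Baxter operators, locate their possible
poles in $p$, and prove the formula of \cite{FR} (Theorem~\ref{T1}). Away from
these poles we prove the Bethe equations for every eigenvalue
(Theorem~\ref{T2}). We then obtain every eigenvector from the off-shell Bethe
vector, and show that this vector is nonzero at every regular solution of
\eqref{BE} (Theorem~\ref{T3}).

The proof identifies the dual of a weight subspace with the quotient of a
bimodule over the shuffle algebra by twisted commutators. On this quotient a
transfer matrix acts as multiplication by a $q$-character. The idea of such a
quotient is due to \cite{FJMM1}, where it is used for a Hamiltonian of toroidal
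$\mathfrak{gl}_1$. The factorization of shuffle algebras by slopes, which we
extend to the bimodule, is due to Negu\c t \cite{N1,N2}.

Section 2 introduces the algebra, its modules and the shuffle algebra.
Section 3 contains the factorizations and the construction of off-shell Bethe
vectors. Transfer matrices are defined in Section 4. The main results are
stated and proved in Section 5.

\section{Quantum loop algebras}

\subsection{The current realization}

Let $I$ be a finite set of {\it colours}. Fix functions $g_{ij}\in\CC(x)$,
$i,j\in I$, such that
\begin{equation}\label{g}
g_{ij}(x)\,g_{ji}(x^{-1})=1,\qquad g_{ij}(0)\ne0,\infty,\qquad g_{ii}(1)=-1 .
\end{equation}
The last condition is used only in Theorem~\ref{T2}. Write
$g_{ij}=N_{ij}/D_{ij}$ with coprime polynomials $N_{ij}$, $D_{ij}$. Variables
will carry colours, and we drop the colour indices that they determine. Thus
$g(x,y)=g_{ij}(x/y)$ if $x$ and $y$ have colours $i$ and $j$, and likewise for
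$N$ and $D$.

The algebra $U$ is generated by the modes of the currents
$$
e_i(x)=\sum_{k\in\ZZ}e_i[k]x^{-k},\qquad
f_i(x)=\sum_{k\in\ZZ}f_i[k]x^{-k},\qquad
\phi^\pm_i(x)=\sum_{k\ge0}\phi^\pm_i[\pm k]x^{\mp k}.
$$
The modes of the $\phi_i^\pm$ commute, the $\phi_i^\pm[0]$ are invertible, and
\begin{equation}\label{rel}
\begin{gathered}
\phi^\pm(x)f(y)=g(x,y)f(y)\phi^\pm(x),\qquad
e(y)\phi^\pm(x)=g(x,y)\phi^\pm(x)e(y),\\
[e_i[k],f_j(y)]=\delta_{ij}\,y^k\bigl(\phi_i^+(y)-\phi_i^-(y)\bigr),
\end{gathered}
\end{equation}
where $g(x,y)$ is expanded in powers of $x^{\mp1}$. There is an anti-involution
$\omega$ of $U$ that exchanges $e_i[k]$ with $f_i[k]$ and fixes
$\phi_i^\pm(x)$.

The two main examples are
$$
g_{ij}(x)=\frac{x-q^{b_{ij}}}{q^{b_{ij}}x-1}\,,\qquad\qquad
g_{ij}(x)=(-1)^{\delta_{ij}}\,
\frac{\prod_{\alpha:i\to j}(x-q_\alpha)}{\prod_{\alpha:j\to i}(1-q_\alpha x)}\,.
$$
In the first, $(b_{ij})$ is a symmetrized generalized Cartan matrix and
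$q^{b_{ii}}\ne1$. In the second, $\alpha$ runs over the arrows of a symmetric
quiver, $q_\alpha\in\CC^\times$, and $q_\alpha\ne1$ for loops. The usual
definitions rescale the $e_i$ and add quadratic and Serre relations. They give
quotients of $U$, so their irreducible highest weight modules are also those
of $U$.

\subsection{Highest weight modules}

A {\it rational highest weight} is a collection $\psi=(\psi_i)_{i\in I}$ of
rational functions that are finite and nonzero at $0$ and $\infty$. Write
$\psi_i=a_i/d_i$ with coprime polynomials $a_i$, $d_i$. The Verma module is
generated by a vector $v$ such that $e_i(x)v=0$ and $\phi_i^\pm(x)$ acts on $v$
by the expansion of $\psi_i(x)$ in $x^{\mp1}$. It equals $\sF v$, where $\sF$
is the free algebra on the $f_i[k]$. Let $L=L(\psi)$ be its irreducible
quotient. It has a nondegenerate form contravariant with respect to $\omega$.

We grade $\sF$ and $L$ by the {\it weight} $\bn\in\ZZ_{\ge0}^I$, where $n_i$
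counts the factors of colour $i$, and we put $n=|\bn|=\sum n_i$. Let
$\Lambda_\bn$ be the ring of Laurent polynomials in $y_1,\dots,y_n$, with $n_i$
variables of colour $i$, that are symmetric in the variables of each colour.
It acts on $\sF_\bn$ by multiplying the series $f(y_1)\cdots f(y_n)$. The
following facts are standard, cf.~\cite{H,N1}.

\begin{proposition}\label{mod}
The action of $\Lambda_\bn$ descends to $L_\bn$, and $\phi^\pm(x)$ acts there
by the expansion of $\psi(x)\prod_ag(x,y_a)$. The spaces $L_\bn$ are
finite-dimensional.
\end{proposition}

\begin{pf}
Fix $i\in I$ and $m\in\ZZ$. There is a derivation of $U$ with
$f_i[k]\mapsto f_i[k+m]$, $e_i[k]\mapsto-e_i[k+m]$ that kills the other
generators. It acts on the Verma module, killing $v$, and preserves the radical
of the contravariant form. On $\sF_\bn v$ it acts as a power sum, and the power
sums generate $\Lambda_\bn$. The formula for $\phi^\pm$ follows from
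\eqref{rel}.

Suppose that a nonzero polynomial in $y$ annihilates all $f_i(y)L_\bmm$ with
$|\bmm|<n$. Then $L_\bn$ is finite-dimensional, so $\phi_i^+(y)$ and
$\phi_i^-(y)$ act on it by expansions of one rational function. By \eqref{rel},
there is a polynomial $c\ne0$ such that all $e_j[k]$ annihilate
$c(y)f_i(y)L_\bn$. Since $L$ is irreducible, $c(y)f_i(y)L_\bn=0$, and the
induction continues.
\end{pf}

A character of $\Lambda_\bn$ is the evaluation at a {\it configuration} of $n$
coloured points of $\CC^\times$. The configurations that occur in $L$, taken
with their algebraic multiplicities, form the {\it $q$-character} of $L$.

\subsection{The shuffle algebra}

A {\it $g$-symmetric function} of weight $\bn$ is a collection of rational
functions $G(y_1,\dots,y_n)$, one for each colouring of the variables of weight
$\bn$, such that
\begin{equation}\label{sym}
G(\dots,y_a,y_{a+1},\dots)=g(y_a,y_{a+1})\,G(\dots,y_{a+1},y_a,\dots).
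\end{equation}
These functions form an associative algebra with the product
\begin{equation}\label{sh}
(G*H)(y)=\sum_{J\sqcup J'=\{1,\dots,n\}}G(y_J)\,H(y_{J'})
\prod_{a\in J,\ b\in J',\ b<a}g(y_b,y_a).
\end{equation}
The {\it shuffle algebra} $\cS$ is the subalgebra generated by the monomials
$y^k$, $k\in\ZZ$, in one variable of any colour, cf.~\cite{E}. It is graded by
the weight $\wt$ and by the homogeneous degree $\deg$. Power sums act by
derivations of \eqref{sh}, so $\cS_\bn$ is a $\Lambda_\bn$-module. For a graded
subalgebra of $\cS$, the superscript $+$ denotes its part of nonzero weight. We
write
$$
\psi G=G(y)\prod\nolimits_a\psi(y_a),
$$
and define $\phi^\pm G$ in the same way. Clearly $\psi(G*H)=\psi G*\psi H$.

Cut the list of variables of $G$ into an initial group $x$ and a final group
$y$, and expand for $|x|\gg|y|$. We write the sum of the results over all cuts
as $\sum G'(x)G''(y)$ and call it the {\it splitting} of $G$. By \eqref{sh},
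the splitting of $G*H$ is obtained from
\begin{equation}\label{split}
\sum G'(x^1)\,H'(x^2)\;G''(y^1)\,H''(y^2)\prod_{a,b}g(x^2_a,y^1_b)
\end{equation}
by taking the product \eqref{sh} in the pair of groups $x^1,x^2$ and in the
pair $y^1,y^2$. Hence $G',G''\in\cS$ for $G\in\cS$.

Expanding in the region $|y_1|\gg\dots\gg|y_n|$, we regard $G\in\cS$ as a
functional on $\sF$, by the rule $\la G,f(y_1)\cdots f(y_n)\ra=G(y)$. Then
$\la G,F_1F_2\ra=\sum\la G',F_1\ra\la G'',F_2\ra$. The number
$\la y^{k_1}*\dots*y^{k_n},f[l_n]\cdots f[l_1]\ra$ is the constant term of
$$
\sum_\sigma\ \prod_ax_a^{k_a+l_{\sigma(a)}}
\prod_{a<b,\ \sigma(a)<\sigma(b)}g(x_b,x_a),\qquad |x_1|\ll\dots\ll|x_n|,
$$
where $\sigma$ runs over the permutations that match the colours. This number
is symmetric in $k$ and $l$. Consequently $y^k\mapsto f[k]$ defines an
anti-isomorphism
$$
\omega:\ \cS\longrightarrow U_f:=\sF/\cS^\perp ,
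$$
and the form $\la G,\omega H\ra$ on $\cS$ is symmetric and nondegenerate. On
homogeneous elements it vanishes unless $\deg G+\deg H=0$.

\subsection{Products of currents}\label{fun}

A functional on $\sF_\bn$ is a collection of formal series in $y_1,\dots,y_n$.
We multiply functionals by \eqref{sh}, expanding $g(y_b,y_a)$ in $y_a/y_b$.
This expansion can only raise the degree in the variables of the left factor.
So, for homogeneous functionals $A_j$, the value of $A_1*\dots*A_r$ on a given
monomial is a finite sum. It vanishes unless $\deg A_1+\dots+\deg A_r$ has a
fixed value and all the partial sums $\deg A_1+\dots+\deg A_j$ lie below a
fixed bound.

Call a functional {\it bounded below} (or {\it above}) if, in each weight, the
degrees of its homogeneous components are so bounded. It follows that arbitrary
functionals form a bimodule, on which the functionals bounded below act from
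the left and those bounded above act from the right. Both actions are
transposes of operators on $\sF$. For elements of $\cS$ these operators
preserve $\cS^\perp$.

We also allow functionals with values in operators on a module. The main one is
$$
\rho(y_1,\dots,y_n)=f(y_1)\cdots f(y_n).
$$

\begin{proposition}\label{int}
The action of $\sF$ on $L$ factors through $U_f$, and $y^k\mapsto e[k]$ extends
to a homomorphism $G\mapsto e(G)$ from $\cS$ to $\End L$. Put
$$
\Delta^-(G)=\sum e(G')\,(\phi^-G''),\qquad
\Delta^+(G)=\sum(\phi^+G')\,e(G'').
$$
Then $\Delta^-(G)$ is bounded below, $\Delta^+(G)$ is bounded above, and
\begin{equation}\label{inter}
\Delta^-(G)*\rho=\rho*\Delta^+(G).
\end{equation}
\end{proposition}

\begin{pf}
Commute $e[k]$ with $f(y_1)\cdots f(y_n)$ by \eqref{rel}. In each term move
$\phi^+$ to the right end and $\phi^-$ to the left end. The result is
\begin{equation}\label{inter1}
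\bigl(e[k]+y^k\phi^-(y)\bigr)*\rho=\rho*\bigl(e[k]+y^k\phi^+(y)\bigr).
\end{equation}
In the Verma module, the subspace $\cS^\perp v$ is stable under $\sF$ and under
the rings $\Lambda_\bn$, hence under $\phi^\pm$. By \eqref{inter1} it is stable
under the $e[k]$. It is therefore a proper submodule, and the ideal $\cS^\perp$
acts on $L$ by zero. The contravariant form gives the claim about $e(G)$.

By \eqref{rel} and \eqref{split}, the maps $\Delta^\pm$ are multiplicative.
Thus the remaining claims follow from the case $G=y^k$, which is
\eqref{inter1}.
\end{pf}

\section{Projections and off-shell Bethe vectors}

From now on we fix a module $W=L(\psi)$ with highest weight vector $v$.

\subsection{Factorizations}

Multiply a nonempty set $J$ of variables of a $g$-symmetric function $G$ by
$\tau$. We say that $G$ has type $<$ (type $\le$) if, for every $J$, it tends
to zero (stays finite) as $\tau\to\infty$. Types $>$ and $\ge$ are defined in
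the same way for $\tau\to0$. By \eqref{g}, each type is preserved by the
product $*$, and also by $G\mapsto\psi G$. In particular, we have subalgebras
$\cS_<$, $\cS_\le$, $\cS_>$, $\cS_\ge$. Set
$$
M=\cS*\psi\cS,\qquad K=M_<\cap M_\ge .
$$
The space $M_\bn$ is a $\Lambda_\bn$-module. Its elements become Laurent
polynomials after multiplication by
\begin{equation}\label{Om}
\Omega(y)=\prod_ad(y_a)\prod_{a<b}D(y_a,y_b).
\end{equation}
Hence $K_\bn$ is finite-dimensional, and so is each component of fixed weight
and degree of the four subalgebras.

An element $G\in M$ can be split in two ways. If the first group of variables
tends to $\infty$, then $G'\in\cS$ and $G''\in M$, by \eqref{split}. If the
second group tends to $0$, then $G'\in M$ and $G''\in\cS$. We use the first way
unless we say otherwise, and we regard $G$ as a functional by expanding it at
$\infty$. Since $\Omega$ is a product of binomials, the expansions along two
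different cuts commute. Therefore types $<$ and $\le$ pass from $G$ to $G'$,
and types $>$ and $\ge$ pass from $G$ to $G''$.

Let $p=(p_i)_{i\in I}$ be variables. For $G\in M$ and $X\in\cS^+$ define the
{\it twisted commutator}
\begin{equation}\label{com}
[G,X]=G*\psi X-p^{\wt X}\,X*G .
\end{equation}
Let $R_\bn\subset\CC[[p]]$ be the localization of $\CC[p]$ at the polynomials
\begin{equation}\label{res}
p^\bmm-\prod_i\psi_i(\kappa)^{m_i}\prod_{i,j}g_{ij}(\kappa)^{m_i(n_j-m_j)},
\qquad \kappa\in\{0,\infty\},\quad 0\le\bmm\le\bn,\quad\bmm\ne0 .
\end{equation}
A point $p\in\CC^I$ is {\it nonresonant} for $\bn$ if none of them vanishes at
it.

\begin{proposition}\label{fac}
Let $G\circ1=G$, and for $X\in\cS^+$ let $G\circ X$ be one of the three
operations $X*G$, $G*\psi X$, $[G,X]$. In the last case extend the scalars in
weight $\bn$ to $R_\bn$. Then $\circ$ gives bijections
$$
M_<\ot\cS_\ge\to M,\qquad K\ot\cS_\ge\to M_\ge,\qquad
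K\ot\cS_<\to M_<,\qquad M_\le\ot\cS_>\to M .
$$
\end{proposition}

\begin{pf}
Fix the total weight $\bn$ and put $\epsilon=1/(n+1)$. Let $\deg_JH$ be the
degree of $H$ in $\tau$ after the variables in $J$ are multiplied by $\tau$.
Filter $M_\bn$ by the {\it level}
$$
\nu(H)=\max_J\,(\deg_JH+\epsilon|J|),
$$
where the empty set contributes $0$. By \eqref{sym} it suffices to take initial
groups $J$. The elements of level $0$ form $M_<$. A positive level
$\nu=k+\epsilon m$ determines both $k$ and $m$. Define the leading part of an
element of this level as the sum of the terms $H'\ot H''$ of its splitting in
which $H'$ has $m$ variables and degree $k$. This is an injective map on the
associated graded space.

The leading part lies in $\cS_\ge\ot M_<$. Indeed, if $H'$ had a pole when some
of its variables tend to $0$, then removing them from $J$ would raise
$\deg_JH+\epsilon|J|$ above $\nu$. If $H''$ did not vanish when some of its
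variables tend to $\infty$, then adding them to $J$ would do the same.

Conversely, let $G\in M_<$, and let $X\in\cS_\ge$ have weight $\bmm\ne0$ and
degree $k$. For each term of \eqref{sh} in $G\circ X$ we have
$\deg_J+\epsilon|J|\le k+\epsilon|\bmm|$, with equality only if $J$ is the set
of variables of $X$. Hence the leading part of $G\circ X$ is $c\,X\ot G$. For
the three operations, $c$ equals respectively
$$
1,\qquad
c_\infty=\prod_i\psi_i(\infty)^{m_i}\prod_{i,j}g_{ij}(\infty)^{m_i(n_j-m_j)},
\qquad c_\infty-p^\bmm .
$$
It is invertible, so the first map is bijective by induction on the level. If
$H\in M_\ge$, then its leading part lies in $\cS_\ge\ot K$, and the induction
stays inside $M_\ge$. This gives the second bijection.

For the fourth, replace $\epsilon$ by $-\epsilon$. For the third, replace
$\epsilon$ by $-\epsilon$ and $\tau$ by $\tau^{-1}$, and use the splitting at
$0$. Level $0$ is now $M_\ge$, and leading parts lie in $M_\ge\ot\cS_<$. For
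$H\in M_<$ they lie in $K\ot\cS_<$. The constants $c$ are nonzero numbers, or
nonzero multiples of \eqref{res} with $\kappa=0$.
\end{pf}

\subsection{The projection}

Put $U_f^>=\omega\cS_>$ and $U_f^\le=\omega\cS_\le$. For $\psi=1$ we have
$M=\cS$, and Proposition~\ref{fac} shows that multiplication identifies $\cS$
with $\cS_\ge\ot\cS_<$ and $U_f$ with $U_f^\le\ot U_f^>$.

\begin{lemma}\label{orth}
For $X\in\cS_\ge$, $G\in\cS_<$, $F_1\in U_f^\le$ and $F_2\in U_f^>$,
$$
\la X*G,F_1F_2\ra=\la X,F_1\ra\,\la G,F_2\ra .
$$
\end{lemma}

\begin{pf}
For any $A,B,H\in\cS$ the symmetry of the form gives
$\la A*B,\omega H\ra=\sum\la H',\omega B\ra\la H'',\omega A\ra$. Comparing
degrees, we see that $\cS_\ge^+*\cS$ annihilates $U_f^>$ and that $\cS*\cS_<^+$
annihilates $U_f^\le$. Now apply \eqref{split} to $X*G$. The expansion of the
factors $g$ preserves the type $<$ of $G'$ and the type $\ge$ of $X''$. So only
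the term with $G'=X''=1$ contributes.
\end{pf}

Thus $U_f^>$ is the annihilator of $\cS_\ge^+*\cS$. Moreover, there are
homogeneous dual bases $G^\alpha$, $F_\alpha^>$ of $\cS_<$, $U_f^>$, and
$X^\beta$, $F_\beta^\le$ of $\cS_\ge$, $U_f^\le$. On any module $L$ the lemma
gives
\begin{equation}\label{rho}
\rho=\rho_\ge*\rho_<,\qquad
\rho_\ge=\sum_\beta X^\beta\ot F^\le_\beta,\qquad
\rho_<=\sum_\alpha G^\alpha\ot F^>_\alpha .
\end{equation}
Define the projection $P:U_f\to U_f^>$ by $P(F_1F_2)=\la1,F_1\ra F_2$, for
$F_1$, $F_2$ as in the lemma. Then
$\rho_<(y)=P\bigl(f(y_1)\cdots f(y_n)\bigr)$.

For $X\in\cS_\ge$ and $F\in U_f^>$ define $F^X\in U_f$ by
$\la H,F^X\ra=\la H*\psi X,F\ra$, $H\in\cS$. Such an element exists by
subsection~\ref{fun}. It lies in $U_f^>$, since $\cS_\ge^+*\cS$ is a right
ideal.

\begin{lemma}\label{eact}
In the module $W$ we have $e(X)Fv=F^Xv$.
\end{lemma}

\begin{pf}
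Evaluate \eqref{inter} for $X$ on $F$ and apply the result to $v$. The
difference $\Delta^-(X)-e(X)$ is a series of elements of $\cS_\ge^+$ with
operator coefficients, so the left hand side gives $e(X)Fv$. On the right hand
side, $\Delta^+(X)v=(\psi X)\,v$.
\end{pf}

\subsection{Off-shell Bethe vectors}

Following \cite{EKP}, define the {\it off-shell Bethe vector} of weight $\bn$
by
$$
\BB(y)=P\bigl(f(y_1)\cdots f(y_n)\bigr)\,v .
$$
For $\xi\in W_\bn^*$ put $G_\xi(y)=\xi(\BB(y))$. This is the unique series of
elements of $\cS_<$ such that $\la G_\xi,F\ra=\xi(Fv)$ for all $F\in U_f^>$.

\begin{proposition}\label{iso}
The map $\xi\mapsto G_\xi$ is an isomorphism $W_\bn^*\to K_\bn$. In particular,
$\Omega(y)\BB(y)$ is a Laurent polynomial.
\end{proposition}

\begin{pf}
The element $y_1\cdots y_n\in\Lambda_\bn$ shifts all modes by one and acts
invertibly on the finite-dimensional space $W_\bn$. So monomials in positive
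modes span $W_\bn$, and the map is injective. By the contravariant form, every
$\xi$ equals $v^*e(X)$ for some $X\in\cS_\ge$, where $v^*$ is the coefficient
of $v$.

By Lemma~\ref{eact}, $G_\xi$ and $\psi X$ agree on $U_f^>$. Since
$\psi X\in M_\ge$, Proposition~\ref{fac} gives $G\in K$ with
$\psi X-G\in\cS_\ge^+*K$. Then $G$ and $G_\xi$ agree on $U_f^>$, so
$G_\xi=G\in K$.

The same proposition identifies $M$ with $\cS_\ge\ot\cS_<\ot K=\cS\ot K$.
Hence $K_\bn\cong(M/\cS^+*M)_\bn$. This quotient is a finite-dimensional
$\Lambda_\bn$-module spanned by $\psi\cS$. Multiplying by a high power of
$y_1\cdots y_n$, we see that it is spanned by $\psi\cS_\ge$. This proves
surjectivity.
\end{pf}

\section{The $R$-matrix and transfer matrices}

Let $V=L(\eta)$ be a second module with a rational highest weight. We introduce
the spectral parameter $z$ by replacing every current $A(x)$ acting on $V$ with
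$A(x/z)$. On $V\ot W$ set
\begin{equation}\label{R}
\cR(z)=\cR_+\cR_0\cR_-,\qquad
\cR_+=\sum_\alpha e(G^\alpha)\ot F_\alpha^>,\qquad
\cR_-=\sum_\beta F_\beta^\le\ot e(X^\beta).
\end{equation}
To define $\cR_0$, denote by $s_c$ the variables of the ring $\Lambda_\bmm$
acting on $V_\bmm$, and by $y_a$ those of $\Lambda_\bn$ acting on $W_\bn$. Then
$\cR_0$ acts on $V_\bmm\ot W_\bn$ by the expansion in $z^{-1}$ of
\begin{equation}\label{R0}
\prod_c\psi(zs_c)^{-1}\ \prod_a\Bigl(\eta(y_a/z)\prod_cg(y_a,zs_c)\Bigr).
\end{equation}
In other words, $\cR_0=h\prod_a\phi^-(y_a)$, where the currents $\phi^-$ and
the operator $h=\prod_c\psi(zs_c)^{-1}$ act on $V$. On each weight subspace of
$V\ot W$ the three factors in \eqref{R} are power series in $z^{-1}$.

Formula \eqref{R} is the triangular form of the $R$-matrix, normalized on the
product of the highest weight vectors. See \cite{KT,EKP} for quantum affine
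algebras and \cite{N1,N2} for the general setting. We take it as the
definition and use no other property of $\cR(z)$.

For example, take one colour, $g(x)=(x-q^2)/(q^2x-1)$ and
$\eta(x)=\psi(x)=(qx-q^{-1})/(x-1)$. Then $V=W=\CC^2$. The operator \eqref{R}
is the identity in weights $0$ and $2$, and in weight $1$ it equals
$$
\frac1{qz-q^{-1}}
\begin{pmatrix}z-1&(q-q^{-1})z\\ q-q^{-1}&z-1\end{pmatrix}.
$$
This is the six-vertex $R$-matrix.

Let $p^{\wt}$ act on $V_\bmm$ by $p^\bmm$. The {\it transfer matrix} is
$$
T_V(z)=\tr_V\bigl(p^{\wt}\,\cR(z)\bigr)\in\End(W_\bn)[[z^{-1},p]] .
$$
It is a formal series in $p$ because $V$ usually has infinitely many weights.
The corresponding trace of $\cR_0$ alone is
\begin{equation}\label{chi}
\chi_V(z;y)=\sum_sp^{\wt s}\prod_c\psi(zs_c)^{-1}
\prod_a\Bigl(\eta(y_a/z)\prod_cg(y_a,zs_c)\Bigr)
\in\Lambda_\bn[[z^{-1},p]],
\end{equation}
where $s$ runs over the $q$-character of $V$. Put
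$$
Q_i(u;y)=\prod_{y_a\ \text{of colour}\ i}(1-y_a/u).
$$
Each summand of \eqref{chi} is a factor independent of $y$ times a ratio of
products of the $Q_i$ at constant multiples of $z$. This is the expression for
the eigenvalues predicted in \cite{FR}.

\section{The spectrum of transfer matrices}

We can now state the main results. The functions $g_{ij}$ satisfy \eqref{g}, the
module $W=L(\psi)$ has an arbitrary rational highest weight, and $\bn$ is any
weight.

\begin{theorem}\label{T1}
There is a unique algebra homomorphism
$\Lambda_\bn\to\End(W_\bn)\ot R_\bn$, $\lambda\mapsto\widehat\lambda$, such that
$$
T_V(z)=\widehat{\chi}_V(z)
$$
for every irreducible module $V$ with a rational highest weight. In particular,
the transfer matrices commute. The Baxter operators $\widehat Q_i(u)$ are
polynomials of degree $n_i$ in $u^{-1}$ with invertible leading coefficients.
They are rational in $p$ and regular at all nonresonant $p$. Their coefficients
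generate the same closed $\CC[[p]]$-algebra as those of the transfer matrices.
\end{theorem}

At a nonresonant $p$, each joint eigenvalue of the Baxter operators has the
form $Q_i(u;t)$, $i\in I$, for a configuration $t=(t_1,\dots,t_n)$. We then say
that $t$ {\it belongs to the spectrum}.

\begin{theorem}\label{T2}
Let $p$ be nonresonant and let $t$ belong to the spectrum. Then, for every
$i\in I$, the polynomial
\begin{equation}\label{BEpol}
Y_i(u;t)=a_i(u)\prod_{b=1}^nN(u,t_b)+p_i\,d_i(u)\prod_{b=1}^nD(u,t_b),
\end{equation}
where $u$ has colour $i$, is divisible by $Q_i(u;t)$ in $\CC[u^{\pm1}]$.
\end{theorem}

Call $t$ {\it regular} if its points of each colour are distinct and all the
values $\psi(t_a)$ and $g(t_a,t_b)$, $a\ne b$, are finite. For regular $t$ the
divisibility in Theorem~\ref{T2} is equivalent to \eqref{BE}.

\begin{theorem}\label{T3}
Let $p$ be nonresonant.
\begin{itemize}
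\item[(i)] Every joint eigenvector of the Baxter operators with eigenvalue $t$
is a linear combination of values and derivatives of $\Omega(y)\BB(y)$ at $t$
and at its colour-preserving permutations.
\item[(ii)] A regular configuration $t$ belongs to the spectrum if and only if
it solves \eqref{BE}. In this case $\BB(t)$ is nonzero and spans the joint
eigenspace. The solution $t$ is isolated, and its multiplicity equals the
dimension of the generalized eigenspace.
\end{itemize}
\end{theorem}

The theorems rest on two propositions. Let $\cI_\bn\subset M_\bn\ot R_\bn$ be
the $R_\bn$-span of the twisted commutators \eqref{com}. It is stable under
$\Lambda_\bn$, because power sums act by derivations.

\begin{proposition}\label{quot}
We have $M_\bn\ot R_\bn=(K_\bn\ot R_\bn)\oplus\cI_\bn$.
\end{proposition}

\begin{proposition}\label{off}
For $\xi\in W_\bn^*$, the coefficient of each power of $z^{-1}$ in
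$$
\xi\bigl(T_V(z)\,\BB(y)\bigr)-\chi_V(z;y)\,\xi\bigl(\BB(y)\bigr)
$$
has the form $\sum_\bmm p^\bmm C_\bmm$, where each $C_\bmm$ is a finite sum of
twisted commutators.
\end{proposition}

\begin{pf}[Proof of Theorem \ref{T1}]
By Propositions~\ref{iso} and~\ref{quot}, the map $\xi\mapsto G_\xi$ induces an
isomorphism
\begin{equation}\label{main}
W_\bn^*\ot R_\bn\cong(M_\bn\ot R_\bn)/\cI_\bn .
\end{equation}
Let $\widehat\lambda$ be the transpose of multiplication by $\lambda$ on the
right hand side. The projection along $\cI_\bn$ extends to a continuous map
$M_\bn[[p]]\to K_\bn[[p]]$. Applying it in Proposition~\ref{off}, we get
$T_V=\widehat\chi_V$.

The coefficients of $\chi_V$ lie in the subring $\Lambda_\bn^{\rm pol}$ of
polynomials, and $\chi_V=\prod_a\eta(y_a/z)$ at $p=0$. Take
$\eta_i(x)=(1-x)/(1-2x)$ for one colour $i$ and $\eta_j=1$ for the others. As
$i$ varies, the coefficients of these products generate
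$\Lambda_\bn^{\rm pol}$. By successive approximation in $p$, the coefficients
in $z^{-1}$ of the $\chi_V$ generate $\Lambda_\bn^{\rm pol}[[p]]$ as a closed
$\CC[[p]]$-algebra. This proves the last claim. It also proves uniqueness,
since $\Lambda_\bn$ is a localization of $\Lambda_\bn^{\rm pol}$.
\end{pf}

It remains to prove the two propositions and Theorems~\ref{T2} and~\ref{T3}.
For Proposition~\ref{off} we will write the action of $\cR(z)$ on $\BB(y)$ as a
conjugation by $\rho_\ge$, twisted by $\psi$. Under the trace and modulo twisted
commutators, the two conjugating factors cancel.

\subsection{The quotient by twisted commutators}

\begin{pf}[Proof of Proposition \ref{quot}]
The first and third bijections of Proposition~\ref{fac} for the operation
$[G,X]$ show that $K_\bn$ and $\cI_\bn$ span $M_\bn\ot R_\bn$.

The same bijections for the operation $G*\psi X$ identify $M$ with
$K\ot\cS_<\ot\cS_\ge$. For $\psi=1$ the first of them identifies
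$\cS_<\ot\cS_\ge$ with $\cS$. Hence $M\cong K\ot\cS$ is a free right
$\cS$-module under this operation. Consider the complex over $\CC[p]$
$$
(M\ot\cS^+\ot\cS^+)[p]\xrightarrow{\ \partial\ }(M\ot\cS^+)[p]
\xrightarrow{\ \partial\ }M[p],
$$
where $\partial(G\ot X)=[G,X]$ and
$$
\partial(G\ot X_1\ot X_2)=(G*\psi X_1)\ot X_2-G\ot(X_1*X_2)
+p^{\wt X_2}(X_2*G)\ot X_1 .
$$
Let $\partial_0$ be the differential at $p=0$. It is the differential of the
bar complex computing $\operatorname{Tor}^{\cS}(M,\CC)$. Since $M$ is free,
this complex is exact in the middle term, and
$K\cap\operatorname{Im}\partial_0=0$.

Suppose that the sum in the proposition is not direct. Clearing denominators,
we find $c\in(M\ot\cS^+)[p]$ with $0\ne\partial c\in K[p]$. Let $l$ be the
order of vanishing of $\partial c$ at $p=0$. If the order of $c$ is less than
$l$, then its lowest homogeneous part in $p$ is a $\partial_0$-cycle, so it
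equals $\partial_0c'$. Replacing $c$ with $c-\partial c'$ raises the order and
does not change $\partial c$. We may therefore assume that $c$ has order at
least $l$. Then the lowest part of $\partial c$ has coefficients in
$K\cap\operatorname{Im}\partial_0=0$, a contradiction.
\end{pf}

\subsection{The action of the $R$-matrix on Bethe vectors}

In this subsection $\rho$, $\rho_\ge$, $\rho_<$ and $\Delta^\pm$ refer to the
module $V$ with its spectral parameter. The elements $\rho_\ge$ and $\rho_<$
are invertible, since their components of weight zero equal $1$. For $G\in M_<$
put
\begin{equation}\label{Z}
Z(G)=\rho_\ge^{-1}*\bigl(\Delta^-(G)\,h\bigr)*\psi\rho_\ge .
\end{equation}
Here $\Delta^-(G)$ is defined by the splitting at $\infty$, in which
$G'\in\cS_<$. All factors are power series in $z^{-1}$. In each weight, every
coefficient of $Z(G)$ is a finite sum of elements of $M\ot\End V$.

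\begin{lemma}\label{neg}
The expansion at $\infty$ of every coefficient of $Z(G)$ is a series of
elements of $\cS_<\ot\End V$.
\end{lemma}

\begin{pf}
Replace $\psi(x)$ with $\psi(x/w)$ in $h$ and in $\psi\rho_\ge$, and expand in
nonnegative powers of $w$. For homogeneous $G\in\cS_<$, expression \eqref{Z}
becomes homogeneous in $y,z,w$ of total degree $\deg G$. So a term of given
degrees in $y$ and $z$ comes from a single power of $w$, and it vanishes if
$\deg G$ is sufficiently negative. It is therefore enough to treat homogeneous
$G\in\cS_<$, to put $z=1$, and to work with power series in $w$. The bimodule
of subsection~\ref{fun} applies to their coefficients.

By the definition of $h$ we have $h\cdot\psi\rho=\rho\cdot h$. Together with
\eqref{inter} and \eqref{rho}, this gives
$$
\bigl(\Delta^-(G)h\bigr)*\psi\rho_\ge*\psi\rho_<
=\bigl(\Delta^-(G)*\rho\bigr)h
=\rho_\ge*\rho_<*\bigl(\Delta^+(G)h\bigr).
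$$
Multiply on the left by $\rho_\ge^{-1}$, which is bounded below, and on the
right by $(\psi\rho_<)^{-1}$, which is bounded above. We obtain
$$
Z(G)=\rho_<*\bigl(\Delta^+(G)h\bigr)*(\psi\rho_<)^{-1}.
$$
Every factor on the right is a series of elements of $\cS_<\ot\End V$. Indeed,
$G'\in\cS_<$, and both $\phi^+(y)$ and $\psi(y/w)$ are series in $y^{-1}$.
\end{pf}

\begin{lemma}\label{act}
For $\xi\in W_\bn^*$ and $F\in U_f^>$ we have, as operators on $V$,
$$
(1\ot\xi)\,\cR(z)\,(1\ot Fv)=\la Z(G_\xi),F\ra .
$$
\end{lemma}

\begin{pf}
Put $G=G_\xi$. Since $U_f^>$ is a subalgebra and $G'\in\cS_<$,
$$
(1\ot\xi)\,\cR_+(1\ot Fv)=\sum_\alpha e(G^\alpha)\la G,F_\alpha^>F\ra
=\sum e(G')\la G'',F\ra .
$$
The factor $\cR_0=h\prod_a\phi^-(y_a)$ acts on $W$ through symmetric
polynomials in the $y_a$, and these preserve $U_f^>$. Hence
$$
(1\ot\xi)\,\cR_+\cR_0(1\ot Fv)=\la\Delta^-(G)h,F\ra .
$$
By Lemma~\ref{eact}, $\cR_-(1\ot Fv)=\sum_\beta F_\beta^\le\ot F^{X^\beta}v$.
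Therefore
$$
(1\ot\xi)\,\cR(z)(1\ot Fv)=\la(\Delta^-(G)h)*\psi\rho_\ge,F\ra .
$$
Multiplication on the left by $\rho_\ge^{-1}$ does not change this value,
because $\cS_\ge^+*\cS$ annihilates $F$.
\end{pf}

\begin{pf}[Proof of Proposition \ref{off}]
A series of elements of $\cS_<$ is determined by its values on $U_f^>$. So
Lemmas~\ref{neg} and~\ref{act} give
$$
\xi\bigl(T_V(z)\BB(y)\bigr)=\tr_V\bigl(p^{\wt}Z(G_\xi)\bigr)
=\sum_\beta\tr_V\bigl(p^{\wt}AF_\beta^\le\bigr)*\psi X^\beta ,
$$
where $A=\rho_\ge^{-1}*(\Delta^-(G_\xi)h)$. Only terms of weight $\bn$ in the
variables $y$ contribute to the trace. For a fixed power of $z^{-1}$ and a
fixed subspace $V_\bmm$ there are finitely many of them. Subtract
$\sum_\beta[\tr_V(p^{\wt}AF_\beta^\le),X^\beta]$, which has the required form.
The operator $F^\le_\beta$ raises the weight in $V$ by $\wt X^\beta$. By
cyclicity of the trace, what remains is
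\begin{align*}
\sum_\beta p^{\wt X^\beta}X^\beta*\tr_V\bigl(p^{\wt}AF_\beta^\le\bigr)
&=\sum_\beta X^\beta*\tr_V\bigl(p^{\wt}F_\beta^\le A\bigr)\\
&=\tr_V\bigl(p^{\wt}\,\rho_\ge*A\bigr)
=\tr_V\bigl(p^{\wt}\Delta^-(G_\xi)h\bigr).
\end{align*}
The operators $e(G')$ with $\wt G'\ne0$ lower the weight in $V$ and do not
contribute to the last trace. It therefore equals
$G_\xi(y)\tr_V\bigl(p^{\wt}h\prod_a\phi^-(y_a)\bigr)=\chi_V(z;y)\,G_\xi(y)$.
\end{pf}

\subsection{Bethe equations and eigenvectors}

We now specialize \eqref{main} at a nonresonant $p$. Put
$$
\beta_a(y)=\psi(y_a)\prod_{b\ne a}g(y_a,y_b)-p_{i_a},
$$
where $i_a$ is the colour of $y_a$. Let $H\in M$, and let $c$ be a Laurent
polynomial in one variable of colour $i$. Denote by $y_{\hat a}$ the list $y$
with $y_a$ omitted. Formula \eqref{sh} gives
\begin{equation}\label{com1}
[H,c](y)=\sum_{a:\ i_a=i}c(y_a)\,H(y_{\hat a})\,\beta_a(y)
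\prod_{b<a}g(y_b,y_a).
\end{equation}
These elements span $\cI_\bn$, because
$[G,X_1*X_2]=[G*\psi X_1,X_2]+p^{\wt X_2}[X_2*G,X_1]$.

\medskip
\begin{pf}[Proof of Theorem \ref{T2}]
We may assume that $n_i>0$. Take $G\in M_\bn$ with first variable $u$ of colour
$i$ and remaining variables $y'$, and put
$$
H(u,y')=G(u,y')\,\frac{d_i(u)\prod_bD(u,y'_b)}{Q_i(u;y')}\,.
$$
Since $g_{ii}(1)=-1$, relation \eqref{sym} shows that $G$ vanishes on the
divisor $u=y'_b$ for each $y'_b$ of colour $i$. By \eqref{Om}, $H$ is then a
finite sum $\sum_lu^lH_l(y')$. Expanding at $u=\infty$, we see that $H_l\in M$.

By \eqref{sym}, $G(y)=G(y_a,y_{\hat a})\prod_{b<a}g(y_b,y_a)$. Using
\eqref{com1} and $D_{ii}(1)=-N_{ii}(1)\ne0$, we find for every $k\in\ZZ$
$$
\sum_l[H_l,y^{k+l}]=\frac{\lambda_k\,G}{N_{ii}(1)}\,,\qquad
\lambda_k(y)=\sum_{u_0\in\CC^\times}\mathop{\rm res}_{u=u_0}\,
\frac{u^{k-1}\,Y_i(u;y)}{Q_i(u;y)}\,du .
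$$
The function $\lambda_k$ is minus the sum of the residues at $0$ and $\infty$.
So it belongs to $\Lambda_\bn$, and its defining formula holds at every
configuration. We have shown that $\lambda_kM_\bn\subset\cI_\bn$, that is,
$\widehat\lambda_k=0$. Hence $\lambda_k(t)=0$ for all $k$, and
$Y_i(u;t)/Q_i(u;t)$ has no poles in $\CC^\times$.
\end{pf}

\begin{pf}[Proof of Theorem \ref{T3}]
Let $\mathfrak m\subset\Lambda_\bn$ be the maximal ideal of $t$. By
\eqref{main}, the map $\theta\mapsto\theta(\BB)$ identifies the functionals on
$M_\bn$ that vanish on $\cI_\bn+\mathfrak mM_\bn$ with the joint eigenspace.
Colour the variables as in $t$. Then $M_\bn$ is a submodule of the finitely
generated $\Lambda_\bn$-module
$\mathcal N=\Omega^{-1}\CC[y_1^{\pm1},\dots,y_n^{\pm1}]$.

(i) By the Artin--Rees lemma,
$M_\bn\cap\mathfrak m^k\mathcal N\subset\mathfrak mM_\bn$ for some $k$. Hence
$\theta$ extends to a functional on $\mathcal N/\mathfrak m^k\mathcal N$. Any
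such functional is a combination of values and derivatives of the numerator at
the permutations of $t$.

(ii) Let $t$ be regular. Since its points of each colour are distinct, the
completion of $\Lambda_\bn$ at $\mathfrak m$ is $\mathcal O=\CC[[y-t]]$. The
completion of $M_\bn$ embeds in that of $\mathcal N$, which consists of Taylor
series at all the permutations of $t$. On $M_\bn$, relations \eqref{sym} express
these series through the one at $t$, with invertible factors. So the completion
of $M_\bn$ embeds in $\mathcal O$.

Choose polynomials $c_a$ in one variable of colour $i_a$ with $c_a(t_a)=1$ and
$c_a(t_b)=0$ for the other points $t_b$ of that colour. Then
$(c_1*\dots*c_n)(t)=1$, so the completion of $M_\bn$ is all of $\mathcal O$.

By \eqref{com1}, the completion of $\cI_\bn$ lies in the ideal
$\mathfrak b=(\beta_1,\dots,\beta_n)$. Take $c=c_a$ in \eqref{com1}, and let
$H$ be the product of the other $c_b$. The result is a unit multiple of
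$\beta_a$ modulo $\mathfrak m\mathfrak b$. By Nakayama's lemma, the completion
of $\cI_\bn$ equals $\mathfrak b$.

Thus the generalized eigenspace of $t$ is dual to $\mathcal O/\mathfrak b$.
This ring is finite-dimensional because $W_\bn$ is, and it is nonzero exactly
when $t$ solves \eqref{BE}. In that case evaluation at $t$ is, up to a scalar,
its only nonzero functional that vanishes on $\mathfrak m$. The corresponding
eigenvector is $\BB(t)$.
\end{pf}

\end{document}
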